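\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\BV}{\mathrm{BV}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{\bf\Large Metric Entropy and the Ruelle Inequality for Flows of
Vector Fields of Bounded Variation
\footnotetext{2020 {\it Mathematics Subject Classification}.
Primary 37A35; Secondary 35Q49, 34A36, 46E36.\endgraf
{\it Key words and phrases.} regular Lagrangian flow, bounded variation,
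Haj\l asz gradient, metric entropy, Ruelle inequality, mixing.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This article shows that the flow of any time-periodic divergence-free vector
field of bounded variation on the torus has finite metric entropy and satisfies
the Ruelle inequality. This answers both parts of a question of Bru\`e, Colombo,
and Johansson, who obtained these conclusions for $W^{1,p}$ fields with $p>1$.
The proof avoids Lusin--Lipschitz estimates for the flow. It bounds the entropy
produced at a given scale by the Haj\l asz gradient of the field at that one
scale. As an application, although Bressan's mixing conjecture has recently been
disproved, the exponential lower bound that it predicts is shown to hold, in the
$\dot H^{-1}$ norm, for every divergence-free BV field and almost every initial
datum. The results are new already for $W^{1,1}$ fields.
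\end{abstract}

\section{Introduction}\label{s1}

By the theory of DiPerna and Lions \cite{dl89} and Ambrosio \cite{a04}, a
divergence-free vector field $b$ with Sobolev or BV regularity in space generates
a unique measure-preserving flow. Much of the quantitative theory of such flows
rests on the pointwise inequality
\begin{equation}\label{haj}
|b(x)-b(y)|\le |x-y|\,[g(x)+g(y)],
\end{equation}
which Haj\l asz \cite{h96} took as the definition of a Sobolev space. If
$b\in W^{1,p}$ with $p>1$, then \eqref{haj} holds with some $g\in L^p$. Crippa and
De Lellis \cite{cd08} integrated it along pairs of trajectories and obtained
Lusin--Lipschitz estimates for the flow. When $p=1$, this method breaks down,
because \eqref{haj} with $g\in L^1$ characterizes the smaller Hardy--Sobolev
space \cite{ks08}.

The best known problem at this endpoint is due to Bressan \cite{b03}. He
conjectured that mixing one half of the torus with the other half to scale
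$\varepsilon$ requires $\int\|\nabla b\|_{L^1}\,dt\gtrsim|\log\varepsilon|$, so that
mixing would be at most exponentially fast. See \cite{cd08,s13,ikx14} for the
analogous bounds with $p>1$, \cite{hsss18} for the Hardy space, and \cite{c23} for
shear flows. For general BV fields, Huysmans and Said \cite{hs25} proved a lower
bound involving a tower of exponentials. Very recently, Bou-Rabee and Cooperman
\cite{bc26} disproved the conjecture by mixing at a cost of order
$|\log\varepsilon|/\log|\log\varepsilon|$.

In another direction, Bru\`e, Colombo, and Johansson \cite{bcj25} developed an
ergodic theory of time-periodic flows of this kind. Using the differentiability
in measure of the flow \cite{ll04,bd22}, they defined Lyapunov exponents for all
BV fields. For $W^{1,p}$ fields with $p>1$, they deduced from the Lusin--Lipschitz
estimates that the metric entropy is finite and satisfies the inequality of Ruelle
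\cite{r78}. (For Pesin's formula in non-smooth settings, see also the preprint
\cite{p26}, whose full text was not available to us.) They then asked the following
in \cite[Question 1.3]{bcj25}.
\begin{quote}
For a time-periodic divergence-free field in $L^1_t\BV_x$, or even in
$L^1_tW^{1,1}_x$, is the metric entropy of the time-one map finite, and does the
Ruelle inequality still hold?
\end{quote}
They also suggested that infinite entropy might accompany a failure of Bressan's
conjecture. The purpose of this article is to show that the answer to both parts is
yes, for all BV fields and in every dimension.

Our estimates can be interpreted through the description of function spaces by Haj\l asz gradients
that depend on the scale. It was introduced by Koskela, Yang, and Zhou \cite{kyz11}
and extended to spaces of homogeneous type by Alvarado, Wang, Yang, and Yuan
\cite{awyy}, who compare such gradients with approximations of the identity having
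exponential decay. In this description, \eqref{haj} is required with a function
$g_j$ only when $|x-y|\sim2^{-j}$. A BV field has such gradients with
$\sup_j\|g_j\|_{L^1}<\infty$, although $\sup_jg_j$ need not be integrable. The distance
between two trajectories passes through many scales and so involves $\sup_jg_j$. We
show that the entropy of a grid of mesh $2^{-j}$ involves $g_j$ alone.

The rest of the article has three sections.

Section \ref{s2} recalls flows, entropy, Lyapunov exponents, and Haj\l asz
gradients, and states the main result, Theorem \ref{main}. Besides answering the
question, it gives an entropy bound that is uniform in the scale and needs no
periodicity. Proposition \ref{sharp} shows that the entropy can be infinite just
beyond BV.

Section \ref{s3} contains the proofs. We smooth the transported partition with a
kernel having exponential tails, so that the logarithm of each smoothed density is
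Lipschitz however irregular the partition is (see Theorem \ref{local}). Bounds on
the logarithmic gradient of a smoothed density were used by Polyanskiy and Wu
\cite{pw16} to compare entropies in information theory. For the Ruelle inequality,
one must also show that sets of small measure carry little entropy, although the
singular part of $Db$ can concentrate on them (see Theorem \ref{small}). For this
we adapt the anisotropic kernels of Bouchut \cite{bo01} and Ambrosio \cite{a04} and
use Alberti's rank-one theorem \cite{al93}. The last step is Ruelle's covering
argument.

Section \ref{s4} gives applications to mixing. Bressan's bound holds for flows that
mix all data of a given resolution (see Theorem \ref{uniform}). Its $\dot H^{-1}$
form holds for any datum after a random perturbation (see Theorem \ref{generic}).

We close with some notation. Throughout, $d\ge2$, $d':=d/(d-1)$, and
$\T^d:=\R^d/\Z^d$. Functions on $\T^d$ are identified with periodic functions on
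$\R^d$, and $|E|$ is the Lebesgue measure of $E$. For $m\in\N$, $\cQ_m$ is the standard
partition of $\T^d$ into $m^d$ cubes of side $1/m$. For a matrix $B$, we write $\|B\|$
for its operator norm, $|B|$ for its Hilbert--Schmidt norm, and
$s_1(B)\ge s_2(B)\ge\cdots$ for its singular values. Constants $C$ and $c$, and those
implicit in $\lesssim$, are positive and depend only on $d$ unless otherwise stated.
We put $0\log0:=0$.

\section{Flows, entropy, and Haj\l asz gradients on the torus}\label{s2}

We first fix the class of vector fields.

\begin{definition}
A field $b\in L^1_{\rm loc}([0,\infty);\BV(\T^d;\R^d))$ is called \emph{admissible} if
$b_t:=b(t,\cdot)$ is divergence-free for almost every $t$. Its \emph{cost} is
$$V(t):=\int_0^t|Db_s|(\T^d)\,ds.$$
A \emph{regular Lagrangian flow} of $b$ is a Borel map $(t,a)\mapsto X_t(a)\in\T^d$ such that
\begin{enumerate}
\item[(i)] each $X_t$ preserves the Lebesgue measure;
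\item[(ii)] for almost every $a$, the curve $t\mapsto X_t(a)$ is locally absolutely
continuous, starts at $a$, and satisfies $\frac{d}{dt}X_t(a)=b_t(X_t(a))$ for almost
every $t$.
\end{enumerate}
\end{definition}

By \cite{a04}, an admissible field has a regular Lagrangian flow, which is unique
up to null sets. We call $b$ \emph{periodic} if $b_{t+1}=b_t$. In this case, uniqueness
gives $X_{t+n}=X_t\circ X_n$ almost everywhere for any $t\ge0$ and $n\in\N$.

\begin{definition}
For finite measurable partitions $\cP$ and $\cR$ of $\T^d$ and a measurable set $E$, let
$$H_E(\cP\,|\,\cR):=-\sum_{P\in\cP}\sum_{R\in\cR}|P\cap R\cap E|
\log\frac{|P\cap R\cap E|}{|R\cap E|}.$$
For $E=\T^d$, this is the usual conditional entropy $H(\cP\,|\,\cR)$. Let also
$H(\cP):=-\sum_{P\in\cP}|P|\log|P|$. The \emph{metric entropy} of a measure-preserving
map $F$ is $h(F):=\sup_\cP h(F,\cP)$, where
$$h(F,\cP):=\lim_{n\to\infty}\frac1nH\left(\cP\vee F^{-1}\cP\vee\cdots\vee F^{-n+1}\cP\right).$$
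The \emph{entropy of the flow at scale $1/m$} is $H_m(t):=H(X_t^{-1}\cQ_m\,|\,\cQ_m)$.
\end{definition}

We use some standard properties of entropy (see \cite[Chapter 4]{w82}). Both $\cQ_m$ and
$X_t^{-1}\cQ_m$ have entropy $d\log m$, and hence
\begin{equation}\label{sym}
H_m(t)=H(\cQ_m\,|\,X_t^{-1}\cQ_m)=H(\cQ_m\vee X_t^{-1}\cQ_m)-d\log m\le d\log m.
\end{equation}
Conditioning also on the partition $\{E,\T^d\setminus E\}$ gives
\begin{equation}\label{split}
H(\cP\,|\,\cR)\le\log2+H_E(\cP\,|\,\cR)+H_{\T^d\setminus E}(\cP\,|\,\cR).
\end{equation}
Let $b$ be periodic and $n\in\N$. The triangle inequality for conditional entropy gives
\begin{equation}\label{subadd}
H_m(t+n)\le H_m(t)+H_m(n).
\end{equation}
Moreover, the partitions $\cQ_{2^j}$ increase to the Borel $\sigma$-algebra, and
$h(F,\cP)\le H(\cP\,|\,F^{-1}\cP)$. Thus,
\begin{equation}\label{ks}
n\,h(X_1)=h(X_n)=\lim_{j\to\infty}h(X_n,\cQ_{2^j})\le\limsup_{m\to\infty}H_m(n).
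\end{equation}

The next lemma collects the known facts needed to state the Ruelle inequality. Part (i)
is the main theorem of Bianchini and De Nitti \cite{bd22}; see \cite{ll04} for $W^{1,1}$
fields. Part (ii) is the basis of the construction of the Lyapunov exponents in
\cite[Theorem 1.1]{bcj25}.

\begin{lemma}\label{diff}
Let $b$ be admissible.
\begin{enumerate}
\item[\rm(i)] For any $t>0$, there exists a measurable $W_t:\T^d\to\R^{d\times d}$ such
that, for any $R>0$,
$$\frac1r\dist\big(X_t(x+rz),\,X_t(x)+rW_t(x)z\big)\to0\quad\text{as }r\to0$$
in measure with respect to $(x,z)\in\T^d\times B(0,R)$.
\item[\rm(ii)] If $b$ is periodic, then $\log^+\|W_1\|\in L^1(\T^d)$ and
$W_n=(W_1\circ X_{n-1})\cdots(W_1\circ X_1)W_1$ almost everywhere.
\end{enumerate}
\end{lemma}

Let $b$ be periodic. By the Oseledets theorem, the \emph{Lyapunov exponents}, repeated
according to their multiplicities, are given almost everywhere by
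$\lambda_j(x)=\lim_{n\to\infty}\frac1n\log s_j(W_n(x))$. For $B\in\R^{d\times d}$, let
$$\Psi(B):=\sum_{j=1}^d\log^+s_j(B)=\max_{0\le j\le d}\log\|{\wedge^j}B\|.$$
Then $0\le\Psi(B)\le d\log^+\|B\|$ and $\Psi(BB')\le\Psi(B)+\Psi(B')$. Kingman's subadditive
ergodic theorem (see \cite[Chapter 10]{w82}) therefore gives
\begin{equation}\label{chi}
\chi(b):=\int_{\T^d}\sum_{j=1}^d\lambda_j^+(x)\,dx
=\lim_{n\to\infty}\frac1n\int_{\T^d}\Psi(W_n(x))\,dx<\infty.
\end{equation}

We turn to Haj\l asz gradients (see \cite{kyz11} and \cite[Section 2]{awyy}).

\begin{definition}
A sequence $\{g_j\}_{j\in\Z}$ of nonnegative measurable functions is a
\emph{$1$-Haj\l asz gradient} of $v$ if, for any $j\in\Z$ and any $x,y$ outside a fixed
null set with $2^{-j-1}\le|x-y|<2^{-j}$,
$$|v(x)-v(y)|\le|x-y|\,[g_j(x)+g_j(y)].$$
\end{definition}

From now on, we fix the kernel
$$\varphi(z):=c_d\exp\left(-\sqrt{1+|z|^2}\right),\qquad z\in\R^d,$$
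with $c_d$ chosen so that $\int\varphi=1$, and we put $\mu_d:=\int|z|\varphi(z)\,dz$. This kernel
is smooth and radially decreasing. Its decisive property is
\begin{equation}\label{loglip}
|\nabla\varphi|\le\varphi.
\end{equation}
No such inequality holds for a Gaussian or a compactly supported kernel.

\begin{lemma}\label{hg}
Let $v\in\BV(\T^d;\R^d)$ and, for any $r>0$,
$$G_rv(y):=\frac1r\int_{\R^d}\varphi(z)\,|v(y+rz)-v(y)|\,dz.$$
Then $\|G_rv\|_{L^1(\T^d)}\le\mu_d|Dv|(\T^d)$, and $\{2e\,G_{2^{-j}}v\}_{j\in\Z}$ is a
$1$-Haj\l asz gradient of $v$.
\end{lemma}

\begin{proof}
The first claim follows from $\|v(\cdot+h)-v\|_{L^1}\le|h|\,|Dv|(\T^d)$. Let $|x-y|\le r$.
By \eqref{loglip}, $\varphi((w-x)/r)\le e\,\varphi((w-y)/r)$ for any $w$. Averaging the inequality
$|v(x)-v(y)|\le|v(w)-v(x)|+|v(w)-v(y)|$ against $r^{-d}\varphi((w-x)/r)\,dw$, we obtain
$|v(x)-v(y)|\le er[G_rv(x)+G_rv(y)]$, which gives the second claim.
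\end{proof}

The main result reads as follows.

\begin{theorem}\label{main}
There exists a constant $C$, depending only on $d$, such that the following statements
hold for any admissible field $b$.
\begin{enumerate}
\item[\rm(i)] For any $t\ge0$ and $m\in\N$, $H_m(t)\le C[1+V(t)]$.
\item[\rm(ii)] For any $t>0$,
$$\limsup_{m\to\infty}H_m(t)\le C+\int_{\T^d}\Psi(W_t(x))\,dx.$$
\item[\rm(iii)] If $b$ is periodic, then $h(X_1)\le CV(1)<\infty$, and the Ruelle
inequality holds:
$$h(X_1)\le\int_{\T^d}\sum_{j=1}^d\lambda_j^+(x)\,dx.$$
\end{enumerate}
\end{theorem}

The space BV consists of the integrable functions whose $L^1$ modulus of continuity is
$O(|h|)$. No weaker modulus guarantees finite entropy.

\begin{proposition}\label{sharp}
Let $\phi:(0,\infty)\to[1,\infty)$ be nonincreasing, with $\phi(r)\to\infty$ as $r\to0$. Then
there exists a bounded periodic divergence-free field $b$ such that
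$$\sup_{t\ge0}\|b_t(\cdot+h)-b_t\|_{L^1(\T^d)}\lesssim|h|\,\phi(|h|)\quad\text{for any }h\ne0,$$
and $b$ has a regular Lagrangian flow with $h(X_1)=\infty$.
\end{proposition}

\section{Relations with smoothed entropies}\label{s3}

To prove Theorem \ref{main}, we need a version of the gradient in Lemma \ref{hg} in which
the shape of the kernel depends on time and position.

\begin{definition}
Let $T>0$. A \emph{frame} is a smooth map $A:[0,T]\times\T^d\to\R^{d\times d}$ with
$\det A=1$. We denote by $\Lambda$ the supremum of $\max\{\|A\|,\|A^{-1}\|\}$ and by $L$
the Lipschitz constant of $A$ on $[0,T]\times\R^d$ for the operator norm. For an admissible
field $b$ and $r>0$, let
$$g^A_r(t,y):=\frac1r\int_{\R^d}\varphi(A(t,y)z)\,\big|A(t,y)[b_t(y+rz)-b_t(y)]\big|\,dz.$$
\end{definition}

If $A$ is the identity matrix, then $L=0$ and $g_r^A(t,\cdot)=G_rb_t$. The next theorem bounds
the entropy produced by a set of particles in terms of the gradient along their own
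trajectories.

\begin{theorem}\label{local}
Let $b$ be admissible and $A$ a frame on $[0,T]$. Then, for any $m\in\N$ and any measurable
$E\subset\T^d$,
\begin{align*}
H_E(X_T^{-1}\cQ_m\,|\,\cQ_m)
&\le\int_0^T\!\!\int_Eg^A_{1/m}(t,X_t(a))\,da\,dt-|E|\log|E|+C|E|\\
&\quad+CL|E|^{1/d}\int_0^T\left(1+\|b_t\|_{L^{d'}}\right)dt,
\end{align*}
where $C$ depends only on $d$ and $\Lambda$.
\end{theorem}

The last integral is finite because $\BV(\T^d)$ embeds into $L^{d'}(\T^d)$.

The proof of Theorem \ref{local} takes three lemmas. Until it is complete, constants may
depend on $d$ and $\Lambda$. We may assume that $|E|>0$. Let $r:=1/m$ and
$\cP:=X_T^{-1}\cQ_m$, and let $\{E_i\}_i$ be those sets $P\cap E$, $P\in\cP$, which have
positive measure. Let $\rho_i(t,\cdot)$ be the density of the image of $\mathbf 1_{E_i}\,da$ under
$X_t$. Then $\sum_i\rho_i\le1$. Define
$$K_t(x,y):=\frac1{r^d}\,\varphi\left(\frac{A(t,y)(x-y)}r\right),\qquad
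u_i(t,x):=\int_{\R^d}K_t(x,y)\rho_i(t,y)\,dy.$$
Each $u_i(t,\cdot)$ is positive, smooth, and periodic. The \emph{smoothed entropy} is
$$S(t):=-\sum_i\int_{\T^d}u_i(t,x)\log u_i(t,x)\,dx.$$
Finally, let
$$Y_t(a,z):=X_t(a)+rA(t,X_t(a))^{-1}z.$$
Since $\det A=1$, a change of variables shows that, for any nonnegative or integrable $f$
on $\T^d$,
\begin{equation}\label{push}
\int_{\T^d}f(x)u_i(t,x)\,dx=\int_{E_i}\int_{\R^d}f(Y_t(a,z))\varphi(z)\,dz\,da.
\end{equation}
In particular, $\sum_i\int_{\T^d} u_i=|E|$. Since $\varphi(Az)\le\varphi(z/\Lambda)$, we also have
\begin{equation}\label{usum}
\sum_iu_i\le\Lambda^d.
\end{equation}

\begin{lemma}\label{score}
Fix $t\in[0,T]$ and omit it from the notation. Then $|\nabla\log u_i|\le\Lambda/r$. Moreover,
there exist nonnegative periodic functions $\theta_i$ with
$\sum_i\int_{\T^d}\theta_i^d\,u_i\,dx\lesssim|E|$ such that, for any $x,y,v\in\R^d$,
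\begin{equation}\label{score2}
|\nabla\log u_i(x)\cdot v|\le\frac{|A(y)v|}r+L\left[\frac{|x-y|}r+\theta_i(x)\right]|v|.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{loglip},
$$|\nabla u_i(x)\cdot v|\le\frac1r\int_{\R^d}K(x,w)\,|A(w)v|\,\rho_i(w)\,dw.$$
This gives the first claim. Since $|A(w)v|\le|A(y)v|+L(|x-y|+|x-w|)|v|$, it also gives
\eqref{score2} with
$$\theta_i(x):=\frac1{u_i(x)}\int_{\R^d}K(x,w)\frac{|x-w|}r\rho_i(w)\,dw.$$
By Jensen's inequality and periodicity,
$$\sum_i\int_{\T^d}\theta_i^d\,u_i\,dx
\le\sum_i\int_{\T^d}\rho_i(w)\int_{\R^d}K(x,w)\frac{|x-w|^d}{r^d}\,dx\,dw
\le\Lambda^d|E|\int_{\R^d}|z|^d\varphi(z)\,dz,$$
as required.
\end{proof}

Next, we compare the smoothed entropy with the discrete one.

\begin{lemma}\label{compare}
For any $t\in[0,T]$,
$$-C|E|\le S(t)-H_E(\cP\,|\,X_t^{-1}\cQ_m)\le C|E|-|E|\log|E|.$$
\end{lemma}

\begin{proof}
For $Q\in\cQ_m$, let $p_{i,Q}:=|E_i\cap X_t^{-1}Q|/|Q|$, and let $u_{i,Q}$ be the mean of
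$u_i(t,\cdot)$ over $Q$. Define
$$S_1:=-\sum_{i,Q}|Q|\,p_{i,Q}\log u_{i,Q},\qquad
S_2:=-\sum_{i,Q}|Q|\,p_{i,Q}\log p_{i,Q}.$$
If $X_t(a)\in Q$, then Lemma \ref{score} gives
$$|\log u_i(t,Y_t(a,z))-\log u_{i,Q}|\le\Lambda\big(\Lambda|z|+\sqrt d\,\big).$$
Hence, by \eqref{push} with $f=\log u_i(t,\cdot)$, we have $|S(t)-S_1|\lesssim|E|$.

For $x,y\in Q$, we have $K_t(x,y)\ge c/|Q|$, and so $u_{i,Q}\ge c\,p_{i,Q}$. From this and
$\log s\le s$, it follows that
$$|E|\log c\le S_2-S_1=\sum_{p_{i,Q}>0}|Q|\,p_{i,Q}\log\frac{u_{i,Q}}{p_{i,Q}}
\le\sum_{i,Q}|Q|\,u_{i,Q}=|E|.$$

Finally, let $p_Q:=\sum_ip_{i,Q}$. Then $p_Q\in[0,1]$, $\sum_Q|Q|p_Q=|E|$, and
$$S_2-H_E(\cP\,|\,X_t^{-1}\cQ_m)=-\sum_Q|Q|\,p_Q\log p_Q.$$
By the concavity of $-s\log s$, this quantity lies in $[0,-|E|\log|E|]$. Adding the three
estimates proves the lemma.
\end{proof}

The third lemma is the central estimate.

\begin{lemma}\label{deriv}
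The function $S$ is absolutely continuous on $[0,T]$ and, for almost every $t$,
$$|S'(t)|\le\int_Eg_r^A(t,X_t(a))\,da+CL|E|^{1/d}\left(1+\|b_t\|_{L^{d'}}\right).$$
\end{lemma}

\begin{proof}
The periodized kernel $\widetilde K(t,x,y):=\sum_{k\in\Z^d}K_t(x+k,y)$ is smooth and positive
on the compact set $[0,T]\times\T^d\times\T^d$, and
$$u_i(t,x)=\int_{E_i}\widetilde K(t,x,X_t(a))\,da.$$
Thus $u_i$ is bounded and bounded away from zero. It is absolutely continuous in $t$, with
$$\partial_tu_i(t,x)=\int_{E_i}\big[\partial_t\widetilde K+b_t(X_t(a))\cdot\nabla_y\widetilde K\big](t,x,X_t(a))\,da,$$
and this is bounded uniformly in $x$ by a multiple of $1+\|b_t\|_{L^1}$. Therefore $S$ is
absolutely continuous and
$S'=-\sum_i\int_{\T^d}(1+\log u_i)\,\partial_tu_i\,dx$ almost everywhere.

For any $f\in C^1(\T^d)$, we have
$$\int_{\T^d}f(x)\widetilde K(t,x,y)\,dx=\int_{\R^d}f\big(y+rA(t,y)^{-1}z\big)\varphi(z)\,dz.$$
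Apply $\partial_t+v\cdot\nabla_y$ to this identity, with $f$ and $v$ held fixed. Then take
$f=1+\log u_i(t,\cdot)$, $y=X_t(a)$, and $v=b_t(y)$, and integrate over $E_i$. Writing
$X:=X_t(a)$ and $Y:=Y_t(a,z)$, we obtain
$$S'(t)=-\sum_i\int_{E_i}\int_{\R^d}\nabla\log u_i(t,Y)\cdot\big[b_t(X)+rB(t,X)z\big]\varphi(z)\,dz\,da,$$
where $B:=(\partial_t+b_t\cdot\nabla_y)(A^{-1})$ satisfies $\|B\|\le\Lambda^2L(1+|b_t|)$.

On the other hand, by \eqref{push} and $\dv b_t=0$,
$$\int_{E_i}\int_{\R^d}\nabla\log u_i(t,Y)\cdot b_t(Y)\,\varphi(z)\,dz\,da
=\int_{\T^d}\nabla u_i(t,x)\cdot b_t(x)\,dx=0.$$
So we may replace $b_t(X)$ by $b_t(X)-b_t(Y)$ in the formula for $S'(t)$. We now apply
Lemma \ref{score} with $x=Y$ and $y=X$, noting that $|Y-X|\le r\Lambda|z|$. This gives
$|S'(t)|\le\mathrm I_1+\mathrm I_2+\mathrm I_3$, where
\begin{align*}
\mathrm I_1&:=\frac1r\int_E\int_{\R^d}\big|A(t,X)[b_t(Y)-b_t(X)]\big|\,\varphi(z)\,dz\,da,\\
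\mathrm I_2&:=L\sum_i\int_{E_i}\int_{\R^d}\big[\Lambda|z|+\theta_i(Y)\big]\,|b_t(Y)-b_t(X)|\,\varphi(z)\,dz\,da,\\
\mathrm I_3&:=\mu_d\Lambda^3L\int_E\big[1+|b_t(X)|\big]\,da.
\end{align*}

The substitution $z\mapsto A(t,X)z$ shows that $\mathrm I_1=\int_Eg_r^A(t,X_t(a))\,da$.

For $\mathrm I_2$, we use H\"older's inequality on $E\times\R^d$ with the measure
$\varphi(z)\,dz\,da$. By \eqref{push} and Lemma \ref{score}, the factor in square brackets has
$L^d$ norm at most $C|E|^{1/d}$. Since $X_t$ preserves the measure, and by \eqref{push} and
\eqref{usum}, both $b_t(X)$ and $b_t(Y)$ have $L^{d'}$ norm at most $C\|b_t\|_{L^{d'}}$. Hence
$\mathrm I_2\lesssim L|E|^{1/d}\|b_t\|_{L^{d'}}$.

H\"older's inequality also gives $\mathrm I_3\lesssim L|E|^{1/d}(1+\|b_t\|_{L^{d'}})$, and the
lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Since $\cP=X_T^{-1}\cQ_m$, we have $H_E(\cP\,|\,X_T^{-1}\cQ_m)=0$. Lemma \ref{compare} at the
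times $0$ and $T$ gives
$$H_E(\cP\,|\,\cQ_m)\le S(0)+C|E|\qquad\text{and}\qquad S(T)\le C|E|-|E|\log|E|.$$
It remains to estimate $S(0)-S(T)$ by Lemma \ref{deriv}.
\end{proof}

We next show that exceptional sets carry no entropy in the limit. The trivial bound in the
following theorem would be $d|E_m|\log m$. This is of no use here, because Lemma \ref{diff}(i)
comes without a rate.

\begin{theorem}\label{small}
Let $b$ be admissible and $T>0$. If $E_m\subset\T^d$ are measurable and $|E_m|\to0$, then
$$\lim_{m\to\infty}H_{E_m}(X_T^{-1}\cQ_m\,|\,\cQ_m)=0.$$
\end{theorem}

To prove it, we decompose the spatial derivative of $b$, as a measure on $[0,T]\times\T^d$,
into its absolutely continuous and singular parts:
$$Db=\nabla b\,dt\,dx+M\nu,\qquad\nu:=dt\otimes|D^sb_t|,\qquad|M|=1.$$
Here $\nabla b$ is integrable, $\nu$ is finite, and $D^sb_t=M(t,\cdot)|D^sb_t|$ for almost every
$t$. Alberti's theorem \cite{al93} states that the density of the singular part of the
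derivative of a BV map, with respect to its total variation, has rank one almost
everywhere. Since $\dv b_t=0$, the trace of $M$ vanishes. Thus, at $\nu$-almost every point,
\begin{equation}\label{rank}
M=\xi\eta^{\mathsf T}\quad\text{with}\quad|\xi|=|\eta|=1\quad\text{and}\quad\xi\cdot\eta=0.
\end{equation}

\begin{lemma}\label{frame}
For any $\varepsilon>0$, there exists a frame $A$ such that
$\int\|AMA^{-1}\|\,d\nu<\varepsilon$.
\end{lemma}

\begin{proof}
For $\alpha>0$ and $N\in\R^{d\times d}$, let
$$\mathcal A_\alpha(N):=\exp\big(\alpha[N^{\mathsf T}N-NN^{\mathsf T}]\big).$$
The exponent is symmetric and has trace zero, so $\mathcal A_\alpha(N)$ is symmetric and has
determinant $1$. If $M$ is as in \eqref{rank}, then
$M^{\mathsf T}M-MM^{\mathsf T}=\eta\eta^{\mathsf T}-\xi\xi^{\mathsf T}$, and hence
$$\mathcal A_\alpha(M)\,M\,\mathcal A_\alpha(M)^{-1}=e^{-2\alpha}M.$$
The maps $N\mapsto\mathcal A_\alpha(N)^{\pm1}$ are bounded and Lipschitz on $\{|N|\le1\}$.
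Therefore, for any smooth matrix field $N$ on $[0,T]\times\T^d$ with $|N|\le1$, the frame
$A:=\mathcal A_\alpha(N)$ satisfies
$$\int\|AMA^{-1}\|\,d\nu\le e^{-2\alpha}\nu([0,T]\times\T^d)+C_\alpha\int|N-M|\,d\nu,$$
where $C_\alpha$ depends only on $d$ and $\alpha$. We first take $\alpha$ large and then take $N$
close to $M$ in $L^1(\nu)$, which is possible because $\nu$ is a finite Borel measure.
\end{proof}

\begin{lemma}\label{conc}
Let $A$ be a frame and $|E_m|\to0$. Then
$$\limsup_{m\to\infty}\int_0^T\!\!\int_{E_m}g^A_{1/m}(t,X_t(a))\,da\,dt\le\mu_d\int\|AMA^{-1}\|\,d\nu.$$
\end{lemma}

\begin{proof}
For any $v\in\BV(\T^d;\R^d)$, any $h\in\R^d$, and any bounded Borel vector field $\Theta$ on $\T^d$,
\begin{equation}\label{transl}
\int_{\T^d}\Theta(y)\cdot[v(y+h)-v(y)]\,dy=\int_0^1\!\!\int_{\T^d}\Theta(w-sh)\cdot d(Dv\,h)(w)\,ds.
\end{equation}
Indeed, this is immediate for smooth $\Theta$, and each side is the integral of $\Theta$
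against a finite vector measure.

Let $r:=1/m$, and let $\rho_t$ be a Borel density, with values in $[0,1]$, of the image of
$\mathbf 1_{E_m}\,da$ under $X_t$. Then $\int\rho_t=|E_m|$. Fix $t$ and $z$, and let $\zeta(y)$ be a
unit vector in the direction of $A(t,y)[b_t(y+rz)-b_t(y)]$. Apply \eqref{transl} with $v=b_t$,
$h=rz$, and
$$\Theta(y):=\rho_t(y)\,\varphi(A(t,y)z)\,A(t,y)^{\mathsf T}\zeta(y).$$
Dividing by $r$ and integrating in $t$ and $z$, we find that the integral in the lemma is at
most $\mathrm J_1+\mathrm J_2$, where
\begin{align*}
\mathrm J_1&:=\int_{\R^d}\Lambda|z|\,\varphi(z/\Lambda)\int_0^1\!\!\int_0^T\!\!\int_{\T^d}
\rho_t(w-srz)\,|\nabla b(t,w)|\,dw\,dt\,ds\,dz,\\
\mathrm J_2&:=\int_{\R^d}\int_0^1\!\!\int\varphi\big(A(t,w-srz)z\big)\,
\big|A(t,w-srz)M(t,w)z\big|\,d\nu(t,w)\,ds\,dz.
\end{align*}

For any $R>0$,
$$\mathrm J_1\le\mu_d\Lambda^{d+2}\left[RT|E_m|+\iint_{\{|\nabla b|>R\}}|\nabla b|\,dw\,dt\right].$$
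Letting first $m\to\infty$ and then $R\to\infty$, we see that $\mathrm J_1\to0$.

The integrand of $\mathrm J_2$ is dominated by $\Lambda|z|\varphi(z/\Lambda)$, and $A$ is continuous.
Hence, as $m\to\infty$,
$$\mathrm J_2\to\int\!\!\int_{\R^d}\varphi(Az)|AMz|\,dz\,d\nu
=\int\!\!\int_{\R^d}\varphi(z)|AMA^{-1}z|\,dz\,d\nu\le\mu_d\int\|AMA^{-1}\|\,d\nu,$$
which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
Given $\varepsilon>0$, fix the frame of Lemma \ref{frame} and apply Theorem \ref{local} with
$E=E_m$. Since $\Lambda$ and $L$ do not depend on $m$, all terms on the right-hand side except
the first tend to zero. By Lemma \ref{conc}, the upper limit of the first term is at most
$\mu_d\varepsilon$. As $\varepsilon$ is arbitrary, the theorem follows.
\end{proof}

We are now ready to prove the main result.

\begin{proof}[Proof of Theorem \ref{main}]
To obtain (i), apply Theorem \ref{local} with $T=t$, $E=\T^d$, and $A$ the identity matrix.
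Since $X_s$ preserves the measure, Lemma \ref{hg} gives
$$H_m(t)\le C+\int_0^t\|G_{1/m}b_s\|_{L^1(\T^d)}\,ds\le C+\mu_dV(t).$$

We next prove (ii). We may assume that $I:=\int_{\T^d}\Psi(W_t)\,dx$ is finite. Let $r:=1/m$.
For $x\in Q\in\cQ_m$, let
$$D_m(x):=\big\{y\in Q:\ \dist\big(X_t(y),\,X_t(x)+W_t(x)(y-x)\big)>r\big\}$$
and $\beta_m(x):=|D_m(x)|/|Q|$. By Lemma \ref{diff}(i) with $R=\sqrt d$, we have
$\|\beta_m\|_{L^1}\to0$. Let $\gamma_m:=\|\beta_m\|_{L^1}^{1/2}+1/m$. In each cube $Q$, choose a point
$x_Q$ at which $\Psi(W_t)+\beta_m/\gamma_m$ does not exceed its mean over $Q$, and let
$E_m:=\bigcup_QD_m(x_Q)$. Then
\begin{equation}\label{choice}
\sum_Q|Q|\,\Psi(W_t(x_Q))+\frac{|E_m|}{\gamma_m}\le I+\gamma_m.
\end{equation}
Since $\Psi\ge0$ and $\gamma_m\to0$, it follows that $|E_m|\to0$.

Fix $Q$ and write $s_j:=s_j(W_t(x_Q))$. The set $W_t(x_Q)(Q-x_Q)$ is contained in a rectangular
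box with half-sides $\sqrt d\,rs_j$. Therefore, all the cubes of $\cQ_m$ that meet
$X_t(Q\setminus E_m)$ lie in the projection to $\T^d$ of one box with half-sides
$r(\sqrt d\,s_j+1+\sqrt d)$. Comparing volumes, we see that there are at most
$(6\sqrt d)^d\exp\Psi(W_t(x_Q))$ such cubes. A probability vector with $N$ nonzero entries has
entropy at most $\log N$. Thus, by \eqref{choice},
$$H_{\T^d\setminus E_m}(X_t^{-1}\cQ_m\,|\,\cQ_m)\le d\log(6\sqrt d)+I+\gamma_m.$$
Combining this with \eqref{split} and Theorem \ref{small}, we obtain (ii).

Finally, let $b$ be periodic. By \eqref{ks}, (i), and (ii), for any $n\in\N$,
$$h(X_1)\le\frac Cn+CV(1)\qquad\text{and}\qquad
h(X_1)\le\frac Cn+\frac1n\int_{\T^d}\Psi(W_n)\,dx.$$
Letting $n\to\infty$ and using \eqref{chi}, we obtain (iii).
\end{proof}

\begin{remark}
The proofs of Theorem \ref{main}(i) and of the finiteness of $h(X_1)$ use neither
Lemma \ref{diff} nor Alberti's theorem. For $W^{1,1}$ fields, $\nu=0$, and the identity frame
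suffices throughout.
\end{remark}

The example for Proposition \ref{sharp} uses Depauw's rotation of a square \cite{d03}. For
realizations of baker's maps by such rotations, see also \cite{ez19,bz23}.

\begin{proof}[Proof of Proposition \ref{sharp}]
It suffices to treat $d=2$, since one can add variables in which nothing moves. On
$[-1,1]^2$, the field with stream function $\max\{|x_1|,|x_2|\}^2$ moves the points of all
concentric squares with the same period. After a quarter of this period, its flow is a
rotation by a right angle. Its extension by zero is bounded, divergence-free, and BV. A
linear change of variables gives a corresponding quarter turn of any rectangle.

Apply a counterclockwise quarter turn to the left and to the right half of $[0,1]^2$, and
then a clockwise quarter turn to the whole square. The composition is the baker's map
$$(x_1,x_2)\mapsto\begin{cases}(2x_1,(1+x_2)/2)&\text{if }x_1<1/2,\\
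(2x_1-1,x_2/2)&\text{if }x_1>1/2.\end{cases}$$
It has the doubling map as a factor, and so has entropy at least $\log2$. It is the time-one
map of a periodic divergence-free field $b^0$ supported in $[0,1]^2$, which is bounded in
$L^\infty\cap\BV$ uniformly in time.

For $j\in\N$, choose powers of two $r_j\le2^{-j}$ with $r_{j+1}\le r_j/2$ and $\phi(r_j)\ge j$. Tile
the strip $\Sigma_j:=\T\times[2^{-j},2^{1-j})$ by squares of side $r_j$. On the square with lower
left corner $x_0$, let
$$b^j(t,x):=2^jr_j\,b^0\big(2^jt,(x-x_0)/r_j\big),$$
and let $b^j:=0$ outside $\Sigma_j$. Then $\|b^j_t\|_{L^\infty}\lesssim1$, $\|b^j_t\|_{L^1}\lesssim r_j$, and
$|Db^j_t|(\T^2)\lesssim1$. Since at most $\phi(|h|)$ indices $j$ satisfy $r_j\ge|h|$, the field
$b:=\sum_{j\in\N}b^j$ satisfies
$$\|b_t(\cdot+h)-b_t\|_{L^1}\lesssim\sum_{j\in\N}\min\{|h|,r_j\}\le|h|\,[\phi(|h|)+2].$$
The flows in the individual squares together form a regular Lagrangian flow of $b$. On each
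square in $\Sigma_j$, the map $X_1$ is a copy of the $2^j$-th iterate of the baker's map. Hence
$h(X_1)\ge\sum_{j=1}^J|\Sigma_j|\,2^j\log2=J\log2$ for any $J\in\N$.
\end{proof}

\section{Exponential lower bounds on mixing}\label{s4}

Let $b$ be admissible. For $\rho_0\in L^2(\T^d)$, let $\rho_t:=U_t\rho_0$ be defined by
$$\int_{\T^d}f\rho_t\,dx=\int_{\T^d}f(X_t(a))\rho_0(a)\,da\qquad\text{for any }f\in L^2(\T^d).$$
This is the solution of $\partial_t\rho+b\cdot\nabla\rho=0$ transported by the flow, and $U_t$ is a
contraction on $L^2(\T^d)$. We use the seminorms
$\|\rho\|_{\dot H^{\pm1}}^2:=\sum_{k\ne0}|k|^{\pm2}|\widehat\rho(k)|^2$.

Fix $\kappa\in(0,1/2)$. Following \cite{b03}, we say that $X_t$ \emph{mixes a set $F$ to scale
$\varepsilon$} if, for any ball $B$ of radius $\varepsilon$,
$$\kappa|B|\le|F\cap X_t^{-1}B|\le(1-\kappa)|B|.$$
The first theorem shows that Bressan's bound is valid for flows that mix all data at once.

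\begin{theorem}\label{uniform}
Let $b$ be admissible and $t\ge0$.
\begin{enumerate}
\item[\rm(i)] Let $m$ be even and $\varepsilon:=1/(2m)$. If $X_t$ mixes to scale $\varepsilon$ every
union of half of the cubes of $\cQ_m$, then $1+V(t)\ge c\kappa|\log\varepsilon|$.
\item[\rm(ii)] There exists a nonzero real trigonometric polynomial $\rho_0$ with mean zero
such that $\|\rho_t\|_{\dot H^{-1}}\ge e^{-C[1+V(t)]}\|\rho_0\|_{\dot H^1}$.
\end{enumerate}
\end{theorem}

In the second theorem, one datum works for all times. Let
$e_k(x):=\cos(2\pi k\cdot x)+\sin(2\pi k\cdot x)$, $k\in\Z^d$. These functions form a real orthonormal
basis of $L^2(\T^d)$. For $\sigma>d$ and independent standard Gaussian variables $\{\xi_k\}_{k\ne0}$, let
$$\omega:=\sum_{k\ne0}|k|^{-\sigma}\xi_ke_k.$$
Almost surely, this series converges absolutely and uniformly, and $\omega\in C^j(\T^d)$ for any
integer $j$ with $0\le j<\sigma-d$.

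\begin{theorem}\label{generic}
Let $b$ be admissible, $f\in L^\infty(\T^d)$ real-valued, $\delta>0$, $\sigma>d$, and
$\rho_0:=f+\delta\omega$. Then the following statements hold almost surely.
\begin{enumerate}
\item[\rm(i)] There exists a random constant $c_0>0$ such that, for any $t\ge0$,
$$\|\rho_t\|_{\dot H^{-1}}\ge c_0\exp\left(-C\sigma\int_0^t|Db_s|(\T^d)\,ds\right),$$
where $C$ depends only on $d$.
\item[\rm(ii)] If $b$ is periodic, then, with $\chi(b)$ as in \eqref{chi},
$$\liminf_{t\to\infty}\frac1t\log\|\rho_t\|_{\dot H^{-1}}\ge-\left(\sigma+\frac32\right)\chi(b).$$
\end{enumerate}
\end{theorem}

Both theorems rest on the next lemma. Let $\Pi_n$ be the orthogonal projection onto the span
of $\{e_k:\ 0<|k|_\infty<n\}$. Note that
\begin{equation}\label{bern}
\|\rho\|_{\dot H^{-1}}\ge\frac{\|\Pi_n\rho\|_{L^2}}{\sqrt d\,n}\qquad\text{and}\qquad
\|\Pi_n\rho\|_{\dot H^1}\le\sqrt d\,n\,\|\Pi_n\rho\|_{L^2}.
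\end{equation}

\begin{lemma}\label{sing}
If $n\ge2\cdot13^d\exp H_{2n}(t)$, then at least $n/2$ singular values of $\Pi_nU_t\Pi_n$ are
not less than $(2^{d+1}n)^{-1/2}$.
\end{lemma}

\begin{proof}
Let $\cR:=\cQ_{2n}\vee X_t^{-1}\cQ_{2n}$. By Jensen's inequality and \eqref{sym},
$$\sum_{R\in\cR}|R|^2\ge e^{-H(\cR)}=(2n)^{-d}e^{-H_{2n}(t)}.$$
Consider the Fej\'er kernel
$$\Phi(x):=\prod_{j=1}^d\frac{\sin^2(\pi nx_j)}{n\sin^2(\pi x_j)}.$$
It is nonnegative, and $\Phi(x)\ge(4n/\pi^2)^d$ when $|x|_\infty\le1/(2n)$. Its Fourier coefficients
lie in $[0,1]$ and vanish when $|k|_\infty\ge n$. Keeping only the pairs $(a,a')$ that lie in the
same element of $\cR$, we obtain
\begin{align*}
\sum_{|k|_\infty,|l|_\infty<n}\left|\int_{\T^d}e^{2\pi i[k\cdot a-l\cdot X_t(a)]}\,da\right|^2
&\ge\iint\Phi(a-a')\,\Phi\big(X_t(a)-X_t(a')\big)\,da\,da'\\
&\ge\left(\frac8{\pi^4}\right)^dn^de^{-H_{2n}(t)}\ge2n^{d-1}.
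\end{align*}
On the left, the term $k=l=0$ equals $1$, and the terms in which exactly one of $k$ and $l$ is
zero vanish. The remaining sum is the squared Hilbert--Schmidt norm of $\Pi_nU_t\Pi_n$, which is
therefore at least $n^{d-1}$.

The range of $\Pi_n$ has dimension less than $(2n)^d$. So the singular values below
$(2^{d+1}n)^{-1/2}$ contribute at most $n^{d-1}/2$ to this sum. Since no singular value exceeds
$1$, there are at least $n^{d-1}/2\ge n/2$ others.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform}]
To show (i), fix $Q\in\cQ_m$, and let $q_P:=|P\cap X_t^{-1}Q|/|Q|$ for $P\in\cQ_m$. Let $F$ be the
union of the $m^d/2$ cubes $P$ with the smallest $q_P$. Since $\sum_Pq_P=1$, these cubes satisfy
$q_P\le2m^{-d}$. The hypothesis, applied to $F$ and the ball inscribed in $Q$, gives
$\sum_{P\subset F}q_P\ge c\kappa$. Hence
$$-\sum_Pq_P\log q_P\ge c\kappa\log(m^d/2).$$
Averaging over $Q$ and using \eqref{sym}, we obtain $H_m(t)\ge c\kappa|\log\varepsilon|$. Now (i)
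follows from Theorem \ref{main}(i).

To show (ii), let $n:=\lceil2\cdot13^de^{C[1+V(t)]}\rceil$, with $C$ as in Theorem \ref{main}. By
Lemma \ref{sing}, there is a real $\rho_0\ne0$ in the range of $\Pi_n$ with
$\|\Pi_n\rho_t\|_{L^2}\ge(2^{d+1}n)^{-1/2}\|\rho_0\|_{L^2}$. By \eqref{bern},
$\|\rho_t\|_{\dot H^{-1}}\ge cn^{-5/2}\|\rho_0\|_{\dot H^1}$, which is (ii).
\end{proof}

For Theorem \ref{generic}, we need one more lemma.

\begin{lemma}\label{random}
Let $b$ and $\rho_0$ be as in Theorem \ref{generic}. Assume that $\Gamma:[0,\infty)\to[0,\infty)$ and
$C_0>0$ satisfy, for any $t\ge0$,
$$\sup_{m\in\N}H_m(t)\le\Gamma(t)\qquad\text{and}\qquad V(t)\le C_0[1+\Gamma(t)].$$
Then, almost surely, there exists $c_0>0$ such that
$\|\rho_t\|_{\dot H^{-1}}\ge c_0\,e^{-(\sigma+3/2)\Gamma(t)}$ for any $t\ge0$.
\end{lemma}

\begin{proof}
By linearity, we may assume that $\delta=1$. For $n\in\N$, let
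$$I_n:=\big\{t\ge0:\ 2\cdot13^de^{\Gamma(t)}\le n\big\},\qquad
\tau_n:=(2^{d+1}n)^{-1/2}\big(\sqrt d\,n\big)^{-\sigma}.$$

First, fix $t\in I_n$ and condition on the variables $\xi_k$ with $|k|_\infty\ge n$. Then
$\Pi_n\rho_t$ is the sum of a fixed vector and the image of a standard Gaussian vector under a
linear map. This map is $\Pi_nU_t\Pi_n$ composed with a diagonal map whose entries are at least
$(\sqrt d\,n)^{-\sigma}$. By Lemma \ref{sing}, at least $n/2$ of its singular values are not less
than $\tau_n$. By the singular value decomposition and the rotation invariance of the Gaussian
measure, the event $\|\Pi_n\rho_t\|_{L^2}\le\tau_n/2$ forces each of at least $n/2$ independent
standard Gaussian variables into a prescribed interval of length $1$. Thus,
\begin{equation}\label{ball}
\mathbb P\big(\|\Pi_n\rho_t\|_{L^2}\le\tau_n/2\big)\le2^{-n/2}.
\end{equation}

Next, we compare different times. Let $\overline b_t$ be the mean of $b_t$ and
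$y(t):=\int_0^t\overline b_s\,ds$. For $l\in\Z^d$, $|\widehat{\rho_t}(l)|$ is the modulus of
$$\int_{\T^d}\rho_0(a)\,e^{-2\pi il\cdot[X_t(a)-y(t)]}\,da.$$
By the Poincar\'e inequality, the time derivative of this integral is bounded by
$$2\pi|l|\,\|\rho_0\|_{L^\infty}\|b_t-\overline b_t\|_{L^1}\lesssim|l|\,\|\rho_0\|_{L^\infty}|Db_t|(\T^d).$$
Consequently, for any $t,t'\ge0$,
\begin{equation}\label{time}
\big|\,\|\Pi_n\rho_t\|_{L^2}-\|\Pi_n\rho_{t'}\|_{L^2}\big|
\lesssim n^{1+d/2}\|\rho_0\|_{L^\infty}|V(t)-V(t')|.
\end{equation}

Let $\gamma:=\sigma+d+2$. On $I_n$, we have $V\le C_0(1+\log n)$. So there is a deterministic set
$I_n'\subset I_n$, with at most $1+C_0(1+\log n)n^\gamma$ points, such that each $t\in I_n$ satisfies
$|V(t)-V(t')|\le n^{-\gamma}$ for some $t'\in I_n'$. By \eqref{ball} and the Borel--Cantelli lemma,
almost surely $\|\Pi_n\rho_{t'}\|_{L^2}>\tau_n/2$ for all large $n$ and all $t'\in I_n'$.

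Since $n^{1+d/2-\gamma}=o(\tau_n)$ and $\rho_0$ is almost surely bounded, \eqref{time} now gives a
random $n_0$ such that $\|\Pi_n\rho_t\|_{L^2}\ge\tau_n/4$ for any $n\ge n_0$ and $t\in I_n$. Given
$t\ge0$, we take $n:=\max\{n_0,\lceil2\cdot13^de^{\Gamma(t)}\rceil\}$ and conclude by \eqref{bern}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
Statement (i) follows from Theorem \ref{main}(i) and Lemma \ref{random} with
$\Gamma:=C(1+V)$.

To prove (ii), let $\varepsilon>0$. By \eqref{chi} and Theorem \ref{main}(ii), there exist
$T,m_0\in\N$ such that $H_m(T)\le[\chi(b)+\varepsilon]T$ for any $m\ge m_0$. For such $m$,
\eqref{subadd} and Theorem \ref{main}(i) give, for any $t\ge0$,
$$H_m(t)\le[\chi(b)+\varepsilon]t+C[1+V(T)].$$
For $m<m_0$, we have $H_m(t)\le d\log m_0$ by \eqref{sym}. Since $V(t)\le(t+1)V(1)$,
Lemma \ref{random} applies with
$$\Gamma(t):=[\chi(b)+\varepsilon]t+C[1+V(T)]+d\log m_0.$$
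Letting $\varepsilon\to0$ along a sequence, we obtain (ii).
\end{proof}

\begin{remark}
\begin{enumerate}
\item[(i)] The exponential order in Theorems \ref{uniform}(ii) and \ref{generic}(i) cannot be
improved, since there are periodic Lipschitz fields on $\T^2$ that mix all $C^1$ data
exponentially fast \cite{elm25}.
\item[(ii)] By Theorem \ref{generic}(ii), a periodic admissible field that mixes all $C^1$ data
exponentially fast has a positive Lyapunov exponent on a set of positive measure. For smooth
maps and for $W^{1,p}$ fields with $p>1$, results of this kind are contained in
\cite[Proposition 1.4]{dkr24} and \cite[Theorem 1.5]{bcj25}, respectively.
\item[(iii)] The exceptional null set in Theorem \ref{generic} depends on $b$, and no claim is
made for the unperturbed datum $f$. This is why the theorem is compatible with \cite{bc26},
where the field is designed for one prescribed datum.
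\end{enumerate}
\end{remark}

\end{document}
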